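\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BD}{\mathbb D}
\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CC}{\mathcal C}\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}\newcommand{\CY}{\mathcal Y}\newcommand{\CZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}\newcommand{\fg}{\mathfrak g}
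\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Kl}{\mathrm{Kl}}\newcommand{\CTm}{\mathrm{CT}}\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\pH}{{}^pH}\newcommand{\pD}{{}^pD}\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}\newcommand{\bs}{\backslash}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sums of Kloosterman Sums and Poincar\'e Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kloosterman terms in the unramified Kuznetsov formula of a split simple adjoint group over a function field add up to $O(q^{-1/2})$, for indices of any fixed height, however large. The curve has genus at least $72$, and the characteristic exceeds twice the Coxeter number. As an application, the Satake parameters of the generic cusp forms obey the Whittaker-weighted Sato--Tate law as the constant field grows.
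\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kloosterman sums enter the theory of automorphic forms through the Kuznetsov formula, where they are summed over the moduli.

Much is known about a single sum. After Weil's bound \cite{Wei48} for $\mathrm{GL}_2$ came the estimates of Stevens \cite{Ste87}, Blomer and Man \cite{BM24} and Linn \cite{Lin26} for general linear groups. For arbitrary split groups the trivial bound is due to D\k{a}browski and Reeder \cite{DR98}. Cai, Chai, Liu and Yang \cite{CCLY26} recently improved it by a power for the longest Weyl element.

Such estimates show that the Poincar\'e series of indices $m$ and $n$ are nearly orthogonal while $mn$ is below a certain fixed power of the level. To go further one needs cancellation between different moduli, as conjectured by Linnik and Selberg. Spectral theory gives such cancellation: see Kuznetsov \cite{Kuz80}, Sarnak and Tsimerman \cite{ST09}, Buttcane \cite{But13} for $\mathrm{GL}_3$, and Cogdell and Piatetski-Shapiro \cite{CPS90} for $\mathrm{GL}_2$ over function fields. However, for large $mn$, even the Ramanujan conjecture only bounds the Kloosterman terms by the size of the main term. It does not give orthogonality.

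In this paper we prove orthogonality over function fields with a large constant field, for all split simple adjoint groups. The norms of the indices may be any fixed power of the discriminant, which plays the role of the level.

Let $G$ be a split simple adjoint group with Coxeter number $h$. Let $B=AN$ be a Borel subgroup, $\delta$ its modulus character, $\alpha_1,\dots,\alpha_r$ the simple roots, $L$ the number of positive roots and $2\rho$ their sum. Let $X$ be a smooth projective geometrically connected curve of genus $g\geq2$ over $\BF_q$, of characteristic $p$. Write $F$ for its function field, $\BA$ for the adeles and $K=\prod_xG(\CO_x)$. We give $K$ volume one. A nontrivial character $\psi_0$ of $\BF_q$ and a nonzero rational differential $\eta$ define a generic character of $N(F)\bs N(\BA)$,
\[\psi(n)=\psi_0\Big(\sum_i\sum_x\mathrm{Tr}\,\mathrm{Res}_x(n_{\alpha_i}\eta)\Big).\]

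An \emph{index} is a finite formal sum $\fm=\sum_x\fm_x\cdot x$ over closed points, where the $\fm_x$ are dominant coweights. Its degree is $\deg\fm=\sum_x\deg(x)\fm_x$ and its \emph{height} is $\langle2\rho,\deg\fm\rangle$. Choose $a_\fm\in A(\BA)$ with $v_x(\alpha_i(a_\fm))=\langle\alpha_i,\fm_x\rangle-v_x(\eta)$. Let $\phi_\fm$ be the function supported on $N(\BA)a_\fm K$ with
\[\phi_\fm(na_\fm k)=q^{-L(g-1)/2}\delta^{1/2}(a_\fm)\psi(n).\]
The Poincar\'e series of index $\fm$ is $P_\fm(y)=\sum_{\gamma\in N(F)\bs G(F)}\phi_\fm(\gamma y)$. It has finite support on $G(F)\bs G(\BA)/K$.

Unfolding $P_\fn$ and splitting the sum defining $P_\fm$ into Bruhat cells gives the geometric side of the Kuznetsov formula
\[\langle P_\fm,P_\fn\rangle=\delta_{\fm,\fn}+\sum_{w\neq1}\CK_w(\fm,\fn).\]
Here $\CK_w(\fm,\fn)$ is the sum over the moduli of the Kloosterman sums of the Weyl element $w$. For the longest element,
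\[\CK_{w_0}(\fm,\fn)=q^{-L(g-1)}\sum_{t\in A(F)}\prod_x\delta^{1/2}(c_x)\Kl(c_x),\qquad \dot w_0c=a_\fm^{-1}\dot w_0ta_\fn,\]
where $\Kl(c_x)$ is the sum of $\ov{\psi(a_\fm ua_\fm^{-1})\psi(a_\fn u'a_\fn^{-1})}$ over the classes of elements $u\dot w_0c_xu'\in G(\CO_x)$, $u,u'\in N(F_x)$, modulo $N(\CO_x)$ on both sides.

Our main theorem bounds the sum of these terms.

\begin{thm}\label{main}
Let $\fm,\fn$ be indices of height at most $D$.
\begin{enumerate}
\item For all $g\geq2$ and all $p$, we have $\sum_{w\neq1}\CK_w(\fm,\fn)\ll1$.
\item If $g\geq72$ and $p>2h$, then
\[\sum_{w\neq1}\CK_w(\fm,\fn)\ll q^{-1/2}.\]
\end{enumerate}
The implied constants depend only on $G$, $g$ and $D$.
\end{thm}

Part (1) is the bound predicted by the Ramanujan conjecture, which has recently been proved over function fields \cite{GLR26,OAI26b}. We give a short independent proof of this bound. The new statement is (2), and its point is that $D$ is arbitrary. For comparison, take $G=\mathrm{PGL}_2$, $\fn=0$ and $\fm$ of large height $D$. Square-root cancellation in every Kloosterman sum would only give $q^{D/4-3(g-1)}$.

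Theorem \ref{main} has the following spectral consequence. Let $\mathcal B(X)$ be an orthonormal basis of Hecke eigenforms for the cusp forms on $G(F)\bs G(\BA)/K$. For $\varphi\in\mathcal B(X)$, let $W_\varphi=\langle\varphi,P_0\rangle$ be its first Whittaker coefficient and $t_x(\varphi)\in\wh A(\BC)/W$ its Satake parameter at $x$. Let $\mu_{\rm ST}$ be the image in $\wh A(\BC)/W$ of the Haar probability measure of a maximal compact subgroup of the dual group $\wh G(\BC)$.

\begin{thm}\label{ST}
Fix $g\geq72$ and $k\geq1$. Let $X$ run through any sequence of curves of genus $g$ over fields $\BF_q$ with $p>2h$ and $q\to\infty$. On each curve choose distinct closed points $x_1,\dots,x_k$ of bounded degree. Then, for every bounded continuous function $f$ on $(\wh A(\BC)/W)^k$,
\[\sum_{\varphi\in\mathcal B(X)}|W_\varphi|^2f\big(t_{x_1}(\varphi),\dots,t_{x_k}(\varphi)\big)\longrightarrow\int f\,d\mu_{\rm ST}^{\otimes k}.\]
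\end{thm}

For example, one may fix a curve and $k$ rational points and extend the constant field. In the vertical Sato--Tate theorems for growing level or weight \cite{ShT16,SaT21}, each fixed Hecke operator eventually falls in the range where termwise estimates suffice. Here the norm of a Hecke operator and the size of the family are both fixed powers of $q$, so termwise estimates reach only finitely many moments. We have not found Theorem \ref{main}(2) or Theorem \ref{ST} in the literature, even for $\mathrm{PGL}_2$.

We now outline the argument. The function $P_\fm$ is the trace of Frobenius on a complex $\CP_\fm$ on the moduli stack of $G$-bundles. By the geometric Casselman--Shalika formula, $\CP_\fm$ is obtained from $\CP_0$ by a Hecke functor. The hard Lefschetz theorem shows that $\CP_\fm$ lies in nonpositive perverse degrees (Proposition \ref{semi}), and this gives (1).

The only obstruction to (2) is that the simple quotient $\CI$ of $\CP_0$ might reappear as a direct summand of one of its own Hecke transforms. Pairing with a single cuspidal Hecke eigensheaf turns such a splitting into a vector in a representation of a power of $\wh G$. This vector determines a proper reductive subgroup. Every proper reductive subgroup acts reducibly on a representation of bounded highest weight (Proposition \ref{larsen}). So a splitting at an index of any height would force a splitting at a small index. For small indices this is impossible, because the Poincar\'e series is supported on one Harder--Narasimhan stratum (Lemmas \ref{small} and \ref{scalar}).

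Several ideas are borrowed. The use of tensor categories of perverse sheaves to study families of characters is due, for commutative groups, to Katz \cite{Kat12} and to Forey, Fres\'an and Kowalski \cite{FFK21}. Recognizing a group from a few representations is the idea of Larsen's alternative \cite{Kat04}. Proposition \ref{semi} is close to the exactness theorem of F\ae rgeman and Raskin for tempered $D$-modules \cite{FR22}, and Sawin and Templier \cite{SaT21} deduced Ramanujan bounds from perversity. The eigensheaf comes from the geometric Langlands correspondence in positive characteristic, established in the preprints \cite{GR25,OAI26a}. We use that correspondence only in Proposition \ref{eigen}.

The method gives nothing over number fields, and we do not make the dependence on $D$ explicit. We do not expect the exponent $1/2$ or the number $72$ to be optimal.

\section{Notations and conventions}\label{notation}

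Let $\lambda_1,\dots,\lambda_r$ be the fundamental coweights and $\rho^\vee$ their sum. Since $G$ is adjoint, they are cocharacters, and the simple roots identify $A$ with $\BG_m^r$. Let $Q_i$ be the standard maximal parabolic subgroup whose Levi subgroup $M_i$ centralizes $\lambda_i$.

A dominant coweight $\mu$ gives an irreducible representation $V_\mu$ of $\wh G$. If $\fm$ is supported in a finite set $S$, then $V_\fm=\boxtimes_{x\in S}V_{\fm_x}$ is a representation of $\wh G^S$. Let $T_\fm$ be the Hecke operator whose Satake transform is the character of $V_\fm$. We choose the convention ($V$ or $V^*$) in which the Casselman--Shalika formula reads
\begin{equation}\label{cs}T_\fm P_0=P_\fm.\end{equation}

In Sections \ref{sec-poinc} and \ref{sec-fibre} everything is over $\ov\BF_q$. Fix $\ell\neq p$ and an isomorphism $\Ql\cong\BC$. Sheaves on $\Bun_G$ are objects of the derived category of ind-constructible $\Ql$-sheaves, as in \cite{AGKRRV}. We omit Tate twists unless weights are discussed. We write $\BD$ for Verdier duality, $\pH^i$ for perverse cohomology, and $\Hom^*(\CF,\CF')=\bigoplus_i\Hom(\CF,\CF'[i])$. A \emph{constituent} of a constructible complex is a simple subquotient of one of its perverse cohomology sheaves.

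For a finite set $S$ of points, the Hecke functors form a monoidal action $(V,\CF)\mapsto V\star\CF$ of $\mathrm{Rep}(\wh G^S)$. Explicitly,
\[V\star\CF=p_{1!}(p_2^*\CF\otimes\CS_V),\]
where $p_1,p_2$ are the two projective morphisms from a bounded part of the Hecke stack to $\Bun_G$, and $\CS_V$ is the Satake sheaf. The functor $V^*\star$ is left and right adjoint to $V\star$.

We call a perverse sheaf \emph{pure} if it is a direct summand of the base change of a pure perverse sheaf defined over a finite field. Constituents of mixed complexes are pure. If $\CF$ is pure and perverse, so are $p_1^*\CF\otimes\CS_V$ and $p_2^*\CF\otimes\CS_V$. The decomposition theorem and the relative hard Lefschetz theorem (\cite[5.3.8, 5.4.5, 5.4.10]{BBD82}; see \cite{Sun12} for stacks) then give
\begin{equation}\label{dec}
V\star\CF\cong\bigoplus_i\CR^i[-i],\qquad \CR^i\cong\CR^{-i},
\end{equation}
where each $\CR^i$ is a locally finite direct sum of simple perverse sheaves.

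We use the Harder--Narasimhan stratification of $\Bun_G$ in the form given in \cite{Sch15}. A stratum has a slope $\nu$, which is a dominant rational coweight. It is the image of the stack of $Q$-bundles of slope $\nu$ with semistable Levi quotient, where $Q$ is the standard parabolic subgroup defined by $\nu$. The map onto the stratum is finite and radicial, so we identify sheaves on the two. The boundary of a stratum of slope $\nu$ meets only strata of slopes $\nu'$ for which $\nu'-\nu$ is a nonzero nonnegative combination of simple coroots.

\section{The Poincar\'e sheaves}\label{sec-poinc}

In this section $g\geq2$ and $p$ is arbitrary. For an index $\fm$, let $\CT_\fm$ be the $A$-bundle with
\[\alpha_i(\CT_\fm)=\Omega_X(-\langle\alpha_i,\fm\rangle),\qquad 1\leq i\leq r.\]
Let $\CY_\fm$ be the stack of $B$-bundles together with an isomorphism of the induced $A$-bundle with $\CT_\fm$. It is smooth of dimension $d_\fm=L(g-1)-\deg2\rho(\CT_\fm)$. The map $\pi_\fm:\CY_\fm\to\Bun_G$ is schematic and of finite type.

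Filtering $N$ by the height of roots presents $\CY_\fm$ as an iterated fibration in stacks $[H^1(X,\mathcal V)/H^0(X,\mathcal V)]$, for vector bundles $\mathcal V$. Hence
\begin{equation}\label{contr}H^j(\CY_\fm,\Ql)=0,\qquad j>0.\end{equation}
The extension class of the $i$-th simple root lies in $H^1(X,\alpha_i(\CT_\fm))$, which surjects onto $H^1(X,\Omega_X)$. These classes define a smooth surjection $(z_1,\dots,z_r):\CY_\fm\to\BG_a^r$ with connected fibres. Let $\CL$ be the Artin--Schreier sheaf of $\psi_0(z_1+\dots+z_r)$, on $\BG_a^r$ or on $\CY_\fm$.

\begin{defn}[The Poincar\'e sheaf]
We put $\CP_\fm=\pi_{\fm!}\CL[d_\fm](d_\fm/2)$.
\end{defn}

If $\fm$ is defined over $\BF_q$, the trace function of $\CP_\fm$ is $\pm P_\fm$. The complex $\CP_\fm$ is unchanged when $\psi_0$ is replaced by $\psi_0^{-1}$, as one sees by acting with $\rho^\vee(-1)$. In particular $P_\fm$ is real.

\begin{thm}[Frenkel--Gaitsgory--Vilonen]\label{fgv}
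We have $V_\fm\star\CP_0\cong\CP_\fm$.
\end{thm}

This is the geometric Casselman--Shalika formula \cite[Theorems 2 and 4]{FGV01}, applied at one point after another and pushed forward to $\Bun_G$.

We call an index $\fu$ \emph{small} if $\langle\alpha_i,\deg\fu\rangle<2g-2$ for all $i$. Then $\CT_\fu$ has strictly dominant degree, so $\CZ_\fu=[\CY_\fu/A]$ is a closed substack of a Harder--Narasimhan stratum. Write
\[\iota:\CZ_\fu\to\Bun_G,\qquad b:\CZ_\fu\to[\BG_a^r/A]\]
for the natural maps. For $J\subset\{1,\dots,r\}$, let $\CC_J$ be the constant perverse sheaf on the smooth closed substack $\{z_i=0\text{ for }i\notin J\}$ of $\CZ_\fu$. We put $\CI_\fu=\iota_{!*}\CC_\emptyset$. It is simple, pure and self-dual.

\begin{lem}\label{small}
Let $\fu$ be small.
\begin{enumerate}
\item We have $\CP_\fu=\iota_!\CW$, where $\CW$ is perverse. Its constituents are the $\CC_J$, each with multiplicity one, and its only simple quotient is $\CC_\emptyset$.
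\item We have $\CP_\fu\in\pD^{\leq0}$. Every nonzero quotient of $\pH^0\CP_\fu$ has $\CI_\fu$ as a constituent, and every nonzero semisimple quotient is isomorphic to $\CI_\fu$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\tau:\BG_a^r\to[\BG_a^r/A]$ be the projection. By base change, $\CP_\fu=\iota_!\CW$ with $\CW=b^*(\tau_!\CL[r])[\dim b]$. The map $b$ is smooth and surjective with connected fibres. So the shifted pullback is fully faithful on perverse sheaves, and its image is closed under subquotients \cite[4.2.5, 4.2.6]{BBD82}. It therefore suffices to study $\tau_!\CL[r]$, which is an external tensor power of the case $r=1$.

Let $r=1$. As $\tau$ is affine, $\tau_!\CL[1]\in\pD^{\geq0}$. The stalk at the open point is $R\Gamma_c(\BG_m,\CL)[1]$, a line in degree $0$. The closed point has dimension $-1$, and the stalk there is $R\Gamma_c(\BG_m,\Ql)[1]$, a line in each of the degrees $0$ and $1$. Thus $\tau_!\CL[1]$ is perverse. Comparing Euler characteristics of stalks, each of the two simple perverse sheaves on $[\BG_a/\BG_m]$ occurs once.

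For general $r$, if $\CF$ is constant along a coordinate axis, then $\Hom(\tau_!\CL[r],\CF)=\Hom(\CL[r],\tau^!\CF)=0$, because the Artin--Schreier sheaf on $\BG_a$ has no cohomology. So $\CC_J$ is not a quotient of $\CW$ when $J\neq\emptyset$.

(2) The functor $\iota_!$ is right t-exact. By adjunction, there is no nonzero map from $\CP_\fu$ to a complex supported on the boundary of $\CZ_\fu$. Hence a nonzero quotient of $\pH^0\CP_\fu$ restricts to a nonzero quotient of $\CW$. Both remaining assertions now follow from (1).
\end{proof}

\begin{prop}\label{semi}
For every index $\fm$, we have $\CP_\fm\in\pD^{\leq0}$.
\end{prop}
\begin{proof}
Let $\CF$ be a pure perverse sheaf on $\Bun_G$ and put $V=V_\fm$. The complex $\CF'=\BD(p_1^*\BD\CF\otimes\CS_V)$ is pure and perverse. Put $\CR=p_{2*}\CF'$. Theorem \ref{fgv} and adjunction give
\begin{equation}\label{adj}
\Hom^*(\CP_\fm,\CF)=\Hom^*(p_2^*\CP_0,\CF')=\Hom^*(\CP_0,\CR).
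\end{equation}
Let $\theta\in H^2(\Bun_G)$ be the Chern class of the determinant of cohomology of the adjoint bundle, with the sign for which $p_1^*\theta$ is ample relative to $p_2$. Under \eqref{adj}, multiplication by $\theta$ on the left corresponds to the Lefschetz operator $\Lambda:\CR\to\CR[2]$ of $p_1^*\theta$ on the right.

On the left, $\theta$ acts through $\pi_\fm^*\theta$, which is zero by \eqref{contr}. So $\Lambda$ induces zero on $\Hom^*(\CP_0,\CR)$. Choose a decomposition $\CR=\bigoplus_i\CR^i[-i]$ with $\CR^i$ perverse. For $i>0$, hard Lefschetz says that the composite
\[\CR^{-i}[i]\longrightarrow\CR\xrightarrow{\ \Lambda^i\ }\CR[2i]\longrightarrow\CR^i[i]\]
is an isomorphism. It also induces zero on $\Hom^*(\CP_0,-)$. Therefore $\Hom^*(\CP_0,\CR^i)=0$ for all $i\neq0$. As $\CP_0\in\pD^{\leq0}$ by Lemma \ref{small}, we obtain
\begin{equation}\label{neg}
\Hom(\CP_\fm,\CF[-a])=\Hom(\CP_0,\CR^0[-a])=0,\qquad a>0.
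\end{equation}

Now $\CP_\fm$ is the extension by zero of its restriction to a quasi-compact open substack $\CU$. Suppose that the top perverse cohomology of this restriction is in degree $a>0$. Take for $\CF$ the intermediate extension of one of its simple quotients. This contradicts \eqref{neg}. So the restriction lies in $\pD^{\leq0}$, and then so does $\CP_\fm$.
\end{proof}

\section{The fibre functor}\label{sec-fibre}

In this section we assume $p>2h$. This implies the conditions on the characteristic in \cite[14.4.1, D.1.1]{AGKRRV}, under which the following theorem holds. Let $\mathrm{LS}$ be the stack of $\wh G$-local systems on $X$ with restricted variation.

\begin{thm}[Restricted geometric Langlands \cite{GR25,OAI26a}]\label{glc}
There is an equivalence
\[\mathbb L:\mathrm{Shv}_{\rm Nilp}(\Bun_G)\xrightarrow{\ \sim\ }\mathrm{IndCoh}_{\rm Nilp}(\mathrm{LS}).\]
It is linear over $\mathrm{QCoh}(\mathrm{LS})$, so the Hecke action corresponds to tensoring with evaluation bundles. Up to a shift, it identifies $R\Hom(\CP_0,-)$ with the functor of global sections. Compact objects of $\mathrm{Shv}_{\rm Nilp}(\Bun_G)$ are compact among all sheaves on $\Bun_G$.
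\end{thm}

With $\mathrm{LS}$ replaced by a union of connected components, this is in \cite[Section 1]{GR25}; see in particular Theorems 1.1.7 and 1.3.9 there. That all components occur is \cite[Theorem 1.4]{OAI26a}.

Consider the maps $\mathsf p:\Bun_{Q_i}\to\Bun_G$ and $\mathsf q:\Bun_{Q_i}\to\Bun_{M_i}$. We call a complex \emph{Eisenstein} if it has the form $\mathsf p_!\mathsf q^*\CF$ for some $i$.

\begin{prop}\label{eigen}
There is a sheaf $\CE$ on $\Bun_G$ with the following properties.
\begin{enumerate}
\item For each finite set $S$ there are isomorphisms $\kappa_V:V\star\CE\to V\otimes\CE$, natural in $V\in\mathrm{Rep}(\wh G^S)$ and compatible with the unit and with tensor products.
\item The space $\Hom^*(\CP_0,\CE)$ is a line in degree $0$.
\item We have $\Hom^*(\CF,\CE)=0$ for every Eisenstein complex $\CF$.
\end{enumerate}
\end{prop}
\begin{proof}
As $g\geq2$, the fundamental group of $X$ surjects onto the free pro-$\ell$ group on two generators. So there is a $\wh G$-local system $\sigma$ with Zariski dense monodromy. It is a formally smooth point of $\mathrm{LS}$ with finite automorphism group. Let $\CE$ correspond under $\mathbb L$ to the direct image of $\Ql$ along $\sigma:\mathrm{Spec}\,\Ql\to\mathrm{LS}$. After trivializing the fibres of $\sigma$ at $S$, the projection formula gives (1). After a shift of $\CE$, Theorem \ref{glc} gives (2).

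Property (3) is the cuspidality of $\CE$, and we recall the standard argument. The object $\CE$ is compact, so it is extended by zero from a quasi-compact open substack. Let $\CTm^d$ be the part of the constant term functor $\mathsf q_!\mathsf p^*$ on which the nilradical bundle of $Q_i$ has degree $d$. Then $\CTm^d\CE=0$ for large $d$.

Let $V$ be the adjoint representation at one point, and let $V=\bigoplus_jV^j$ be its grading by the connected centre of $\wh M_i$. By the compatibility of geometric Satake with Levi subgroups \cite[Section 4.3]{BG02}, the complex $\CTm^d(V\star\CE)$ has a finite filtration whose graded pieces are shifts of $V^j\star\CTm^{d-j}\CE$. Suppose that $d$ is maximal with $\CTm^d\CE\neq0$, and let $j>0$ be maximal with $V^j\neq0$. Then $V^j\star\CTm^d\CE$ is a shift of $\CTm^{d+j}(V\otimes\CE)=0$. This is impossible, since the identity functor is a summand of $(V^j)^*\star V^j\star$.

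Thus $\mathsf q_!\mathsf p^*\CE=0$ for every maximal parabolic subgroup. The functor $\mathsf q_*\mathsf p^!$ is isomorphic to the functor $\mathsf q_!\mathsf p^*$ of the opposite parabolic subgroup. This is the second adjointness theorem of \cite{DG16}, a form of hyperbolic localization which holds equally for $\ell$-adic sheaves. Now (3) follows by adjunction.
\end{proof}

From now on we write $\CI=\CI_0$. The next lemma is a variant of the theorem of \cite{GR25} that the $!$- and $*$-versions of $\CP_0$ differ by Eisenstein series.

\begin{lem}\label{cusp}
The map $\CP_0\to\CI$ induces an isomorphism $\Hom^*(\CI,\CE)\cong\Hom^*(\CP_0,\CE)$. For every constituent $\CF\not\cong\CI$ of $\CP_0$, we have $\Hom^*(\CF,\CE)=0$.
\end{lem}
\begin{proof}
By Lemma \ref{small}(1), it is enough to show that $\Hom^*(-,\CE)$ vanishes on $\iota_!\CC_J$ for $J\neq\emptyset$, and on every constructible complex supported on the boundary of $\CZ_0$. We use that, for a parabolic subgroup $Q\subset Q_i$,
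\begin{equation}\label{cart}\Bun_Q=\Bun_{Q_i}\times_{\Bun_{M_i}}\Bun_{Q\cap M_i}.\end{equation}

Let $i\in J$. The support of $\CC_J$ in $\Bun_B$ is defined by conditions on the $A$-bundle and on the $z_j$ with $j\notin J$. These depend only on the induced $(B\cap M_i)$-bundle. So $\CC_J$ is a pullback from $\Bun_{B\cap M_i}$. By \eqref{cart} and base change, $\iota_!\CC_J$ is Eisenstein.

The substack $\CZ_0$ is closed in the stratum of slope $\nu_0=(2g-2)\rho^\vee$. Consider a stratum, of slope $\nu$ and parabolic subgroup $Q$, which meets the boundary of $\CZ_0$. Since $\nu-\nu_0$ is a nonzero nonnegative combination of simple coroots, $\langle\alpha_i,\nu\rangle>2g-2$ for some $i$. In particular $Q\subset Q_i$.

The unipotent radical of $Q_i$ has a $Q$-stable filtration whose quotients are representations of the Levi quotient of $Q$, on each of which the connected centre acts by a character. These representations have height at most $2h-2<p$. A representation of height less than $p$ carries semistable principal bundles to semistable vector bundles \cite{IMP03}. On our stratum the associated vector bundles are therefore semistable, of slope at least $\langle\alpha_i,\nu\rangle>2g-2$. So their $H^1$ vanishes.

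It follows that the stratum is a gerbe, with connected unipotent fibre groups, over an open substack of $\Bun_{Q\cap M_i}$. Every complex on the stratum is then a pullback, and by \eqref{cart} its extension by zero is Eisenstein. Finally, a complex supported on the boundary of $\CZ_0$ is a filtered colimit of finite successive extensions of such complexes.
\end{proof}

Fix a finite set $S$ and a generator $\epsilon$ of the line $\Hom^*(\CI,\CE)$. For $U\in\mathrm{Rep}(\wh G^S)$ put
\[\epsilon_U=\kappa_U\circ(U\star\epsilon):U\star\CI\longrightarrow U\otimes\CE.\]
By adjunction and Proposition \ref{eigen}(1), for every $\CF$,
\begin{equation}\label{tensor}
\Hom^*(U\star\CF,\CE)=\Hom^*(\CF,U^*\star\CE)=U^*\otimes\Hom^*(\CF,\CE).
\end{equation}
Thus $\Hom^*(U\star\CI,\CE)$ is $U^*$, placed in degree $0$. By the compatibility of $\kappa$ with the evaluation map, $\xi\in U^*$ corresponds to $(\xi\otimes1)\circ\epsilon_U$.

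\begin{defn}[The fibre functor]
For a morphism $\phi:U\star\CI\to U'\star\CI$, let $\omega(\phi):U\to U'$ be the unique linear map such that
\[\epsilon_{U'}\circ\phi=(\omega(\phi)\otimes1)\circ\epsilon_U.\]
A linear map between representations of $\wh G^S$ is \emph{geometric} if it has the form $\omega(\phi)$. A vector in $U$ is geometric if the corresponding map $\one\to U$ is.
\end{defn}

\begin{lem}\label{closure}
Equivariant maps are geometric. Linear combinations, composites and tensor products of geometric maps are geometric. A map $U\to U'$ is geometric if and only if the corresponding vector in $U'\otimes U^*$ is.
\end{lem}
\begin{proof}
By uniqueness, $\omega$ is linear and respects composition. Naturality of $\kappa$ gives $\omega(f\star\CI)=f$ for equivariant $f$. Compatibility of $\kappa$ with tensor products gives
\[\epsilon_{V\otimes U}=(\kappa_V\otimes1_U)\circ(V\star\epsilon_U).\]
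Applying $V\star$ to the equation defining $\omega(\phi)$, we find $\omega(V\star\phi)=1_V\otimes\omega(\phi)$. The flip of two tensor factors is equivariant, so $\omega(\phi)\otimes1_V$ is geometric too. This proves the assertion on tensor products. The last assertion follows because evaluation and coevaluation are equivariant.
\end{proof}

\begin{lem}\label{scalar}
If $\fu$ is a small index supported in $S$, then every geometric endomorphism of $U=V_\fu$ is scalar.
\end{lem}
\begin{proof}
Write $U\star\CI=\bigoplus_i\CR^i[-i]$ as in \eqref{dec}. The space $\Hom^*(U\star\CI,\CE)$ is concentrated in one degree, and $\CR^i\cong\CR^{-i}$. Hence $\Hom^*(\CR^i,\CE)=0$ for $i\neq0$.

Consider the map $s:\CP_\fu=U\star\CP_0\to U\star\CI$. By Lemma \ref{cusp} and \eqref{tensor}, it induces an isomorphism on $\Hom^*(-,\CE)$. Its component $\CP_\fu\to\CR^0$ factors through $\pH^0\CP_\fu$. Write $\CR^0=\CR'\oplus\CR''$, where $\CR'$ is the image of $\pH^0\CP_\fu$. The component of $s$ in $\CR''$ is zero, so $\Hom^*(\CR'',\CE)=0$. Therefore
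\[U^*=\Hom(U\star\CI,\CE)=\Hom(\CR',\CE).\]
By Lemma \ref{small}(2), $\CR'$ is simple. An endomorphism $\phi$ of $U\star\CI$ acts on $\Hom(\CR',\CE)$ through its component $\CR'\to\CR'$, which is a scalar. This action is the transpose of $\omega(\phi)$.
\end{proof}

We can now pass from small indices to all indices.

\begin{thm}\label{key}
Assume $g\geq72$. If $\fm\neq0$, then no shift of $\CI$ is a direct summand of $V_\fm\star\CI$.
\end{thm}
\begin{proof}
Let $S$ be the support of $\fm$, and put $V=V_\fm$ and $\Gamma=\wh G^S$. Suppose that $\CI[j]$ is a summand of $V\star\CI$. Applying $\Hom^*(-,\CE)$ shows that $j=0$. The inclusion and the projection give, by Lemma \ref{closure}, geometric vectors
\[v\in V,\qquad \xi\in V^*,\qquad \xi(v)=1.\]
So $y=(v,\xi)$ is a geometric vector of $E=V\oplus V^*$.

Let $\Gamma y_0$ be a closed orbit in the closure of $\Gamma y$. The pairing of the two components is an invariant function on $E$, so $y_0\neq0$. As $V$ is irreducible and nontrivial, the stabilizer $H$ of $y_0$ is a proper subgroup of $\Gamma$. It is reductive by Matsushima's criterion. By Proposition \ref{larsen}, $H$ acts reducibly on some $U=V_\fu$ with
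\[\langle\alpha_i,\deg\fu\rangle\leq140<2g-2,\qquad 1\leq i\leq r.\]
Thus $\fu$ is small, and there is an $H$-equivariant idempotent $e\in\End(U)$ different from $0$ and $1$.

The map $\gamma y_0\mapsto\gamma e\gamma^{-1}$ is an equivariant morphism from the closed orbit to $\End(U)$. Since $\Gamma$ is reductive, it extends to an equivariant polynomial map $f:E\to\End(U)$. Write $f(y)=\sum_kf_k(y^{\otimes k})$ with equivariant linear maps $f_k:E^{\otimes k}\to\End(U)$. By Lemma \ref{closure}, $f(y)$ is a geometric endomorphism of $U$.

The coefficients of the characteristic polynomial of $f$ are invariant functions on $E$, so they agree at $y$ and $y_0$. Hence both $0$ and $1$ are eigenvalues of $f(y)$. This contradicts Lemma \ref{scalar}.
\end{proof}

\section{The proof of Theorem \ref{main}}

For an index $\fm$, put $H^i(\fm)=H^i_c(\Bun_{G,\ov\BF_q},\CP_\fm\otimes\CP_0)$. By Verdier duality,
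\begin{equation}\label{dual}H^i(\fm)^*=\Hom(\CP_\fm,\BD\CP_0[-i]).\end{equation}

\begin{prop}\label{vanish}
We have $H^i(\fm)=0$ for $i>0$. If $g\geq72$, $p>2h$ and $\fm\neq0$, then also $H^0(\fm)=0$.
\end{prop}
\begin{proof}
By Proposition \ref{semi}, $\CP_\fm\in\pD^{\leq0}$ and $\BD\CP_0\in\pD^{\geq0}$. The first assertion follows from \eqref{dual}.

Suppose that $H^0(\fm)\neq0$. Then there is a nonzero map $\pH^0\CP_\fm\to\BD(\pH^0\CP_0)$. The dual of its image is a nonzero quotient of $\pH^0\CP_0$. By Lemma \ref{small}(2) and the self-duality of $\CI$, we see that $\CI$ is a constituent of $\CP_\fm=V_\fm\star\CP_0$.

The restriction of $V_\fm\star\CP_0$ to a quasi-compact open substack depends only on the restriction of $\CP_0$ to a larger one, where $\CP_0$ has finitely many constituents. So $\CI$ is a constituent of $V_\fm\star\CF$ for some constituent $\CF$ of $\CP_0$. By \eqref{dec}, a shift of $\CI$ is a direct summand of $V_\fm\star\CF$. Then $\Hom^*(\CF,\CE)\neq0$ by \eqref{tensor}, and $\CF\cong\CI$ by Lemma \ref{cusp}. This contradicts Theorem \ref{key}.
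\end{proof}

\begin{lem}\label{betti}
Let $\fm$ be defined over $\BF_q$, of height at most $D$. Then $H^i(\fm)$ has weights at most $i$, the sum $\sum_i\dim H^i(\fm)$ is bounded in terms of $G$, $g$ and $D$, and
\[\langle P_\fm,P_0\rangle=\pm\sum_i(-1)^i\mathrm{tr}\big(\mathrm{Frob},H^i(\fm)\big).\]
\end{lem}
\begin{proof}
By the K\"unneth formula, $H^*(\fm)$ is the compactly supported cohomology of $\CY_\fm\times_{\Bun_G}\CY_0$ with coefficients in an Artin--Schreier sheaf, shifted and twisted so as to be pure of weight $0$.

Since $H^1(X,\Omega_X^{\otimes k})=0$ for $k\geq2$, the map $\CY_0\to\BG_a^r$ is a tower of gerbes under vector groups. It has a section, and the fibres of the section $\BG_a^r\to\CY_0$ are affine spaces. So we may replace the stack above by the scheme $Y=\CY_\fm\times_{\Bun_G}\BG_a^r$, at the cost of an even shift and the matching Tate twist. The trace formula and Deligne's theorem \cite{Del80} for $Y$ give the last assertion and the first.

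Over $\ov\BF_q$, the index $\fm$ has at most $D$ points in its support, and there are finitely many possibilities for its coweights. Curves of genus $g$ with at most $D$ marked points occur in a family of finite type over $\BZ$, which we may take to have affine base. The construction of $Y$ and of its phase function works in this family. So $Y$ is a disjoint union of a bounded number of locally closed affine pieces, for which the number of variables, the number of equations, and the degrees of the equations and of the phase are bounded. The Betti numbers of an Artin--Schreier sheaf on such a piece are bounded in terms of these data \cite[Theorem 12]{Kat01}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{main}]
By the uniqueness of the Harder--Narasimhan reduction, only the identity cell contributes to $\langle P_0,P_0\rangle$. Hence $\langle P_0,P_0\rangle=1$.

Write $V_\fn^*\otimes V_\fm=\bigoplus_\fl V_\fl^{\oplus n_\fl}$. The indices $\fl$ which occur have height at most $2D$, the sum of the $n_\fl$ is bounded in terms of $G$ and $D$, and $n_0=\delta_{\fm,\fn}$. By \eqref{cs},
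\[\sum_{w\neq1}\CK_w(\fm,\fn)=\langle T_\fn^*T_\fm P_0,P_0\rangle-\delta_{\fm,\fn}=\sum_{\fl\neq0}n_\fl\langle P_\fl,P_0\rangle.\]
By Proposition \ref{vanish} and Lemma \ref{betti}, each term on the right is $O(1)$. It is $O(q^{-1/2})$ when $g\geq72$ and $p>2h$.
\end{proof}

\section{The proof of Theorem \ref{ST}}

Let $S$ be a finite set of closed points. The Hecke operators at $S$ are commuting bounded normal operators on $L^2(G(F)\bs G(\BA)/K)$. Let $\mu_S$ be the spectral measure of the unit vector $P_0$. It is a probability measure on the set of points of $(\wh A(\BC)/W)^S$ at which dual representations have complex conjugate characters. As $\wh G$ is simply connected, the fundamental characters identify this set with a real vector space, and the characters of the $V_\fm$ span the polynomial functions on it.

The integral of the character of $V_\fm$ against $\mu_S$ is $\langle P_\fm,P_0\rangle$. Suppose that $|S|$ is fixed and that the degrees of its points are bounded. By Theorem \ref{main}(2), all moments of $\mu_S$ tend to those of $\mu_{\rm ST}^{\otimes S}$. The latter measure has compact support, so
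\begin{equation}\label{weak}\mu_S\longrightarrow\mu_{\rm ST}^{\otimes S}\quad\text{weakly}.\end{equation}
Let $P'$ be the projection of $P_0$ to the orthogonal complement of the cusp forms. For $S=\{x_1,\dots,x_k\}$, the sum in Theorem \ref{ST} differs from $\int f\,d\mu_S$ by at most $\|P'\|^2\sup|f|$. It remains to prove the following.

\begin{lem}
We have $\|P'\|\to0$.
\end{lem}
\begin{proof}
We construct a Hecke operator with cuspidal image, following an idea of Lindenstrauss and Venkatesh \cite{LV07}. A curve over a finite field has a divisor of degree $g+1$. By Riemann--Roch there is a nonconstant $u\in F$ with divisor $\sum_{x\in S}n_xx$, where $n_x\neq0$ and $\sum_x|n_x|\deg x\leq2g+2$. Consider the function on $\wh A^S$ given by
\[R(t)=\prod_{i=1}^r\ \prod_{(w_x)\in W^S}\Big(\prod_{x\in S}(w_x\lambda_i)(t_x)^{n_x}-1\Big).\]
It is nonzero and $W^S$-invariant, so it defines a Hecke operator at $S$.

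The normalized constant term along $Q_i$ intertwines this operator with the Hecke operator of $M_i$ given by the same function. In the Hecke algebra of $M_i$, the element $R$ is a multiple of $\prod_x\lambda_i(t_x)^{n_x}-1$. The monomial here acts as translation by $\lambda_i(u)^{\pm1}$. This is a rational point of the centre of $M_i$, so it acts trivially on automorphic functions. Hence $RP_0$ is cuspidal. Since $R$ preserves both the cusp forms and their orthogonal complement, $RP'=0$. Therefore
\[\|P'\|^2\leq\mu_S(\{R=0\}).\]
The set $\{R=0\}$ is closed and has measure zero for $\mu_{\rm ST}^{\otimes S}$. As $X$ varies there are only finitely many possible tuples $(n_x)$, hence finitely many functions $R$. By \eqref{weak}, the right hand side tends to $0$.
\end{proof}

\appendix

\section{A form of Larsen's alternative}

We work over $\BC$. Let $S$ be a finite set of points, each counted with degree one. Let $\vartheta$ be the highest root of $\wh G$, so that $V_\vartheta=\wh\fg$ and $\langle\alpha_i,\vartheta\rangle\leq2$ for all $i$.

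\begin{prop}\label{larsen}
Let $H$ be a proper closed subgroup of $\wh G^S$. Then $H$ acts reducibly on $V_\fu$ for one of the indices
\[\fu=\vartheta\cdot x,\qquad \fu=\vartheta\cdot x+\vartheta\cdot x',\qquad \fu=140\rho^\vee\cdot x,\qquad x,x'\in S,\ x\neq x'.\]
\end{prop}
\begin{proof}
Let $H_x$ be the projection of $H$ to the factor $x$. Suppose first that $H_x=\wh G$ for all $x$. A subalgebra of a product of simple Lie algebras which surjects onto each factor and each pair of factors is the whole product. So, by Goursat's lemma, the image of $\mathrm{Lie}\,H$ in some pair of factors is the graph of an automorphism of $\wh\fg$. The invariants of $\mathrm{Lie}\,H$ in $\wh\fg\boxtimes\wh\fg$ then form an $H$-stable line.

Suppose next that $H_x\neq\wh G$ for some $x$. We may assume that $H_x$ acts irreducibly on $\wh\fg$. Then $\mathrm{Lie}\,H_x=0$, so $H_x$ is finite. It lies in a maximal compact subgroup, with Lie algebra $\mathfrak k$. We bound the order of $\Ad H_x$ by the classical argument for Jordan's theorem. Let $\|\cdot\|$ be the operator norm on $\End(\wh\fg)$ for an invariant Hermitian form.

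We claim that $\|a-1\|\geq1/2$ for all $a\neq1$ in $\Ad H_x$. Otherwise, choose $a\neq1$ with $c=\|a-1\|<1/2$ minimal. For any two conjugates $a',a''$ of $a$, the commutator satisfies $\|[a',a'']-1\|\leq2c^2<c$. So the conjugates of $a$ commute. They are automorphisms of $\wh\fg$ whose eigenvalues have arguments less than $2\pi/3$ in absolute value, so their principal logarithms are derivations. These logarithms span a nonzero abelian $H_x$-stable subalgebra of $\wh\fg$. This contradicts irreducibility and proves the claim.

Each element of $\Ad H_x$ has the form $\exp(\mathrm{ad}\,Y)$ with $Y\in\mathfrak k$ and $\|\mathrm{ad}\,Y\|\leq2\pi$, as one sees by conjugating into the fundamental alcove. Choose one $Y$ for each element. The exponential does not increase distances between skew-Hermitian operators, so the chosen points are at mutual distance at least $1/2$. The open balls of radius $1/4$ around them are disjoint and lie in the ball of radius $2\pi+1/4$. As $\dim\mathfrak k=2L+r\leq3L$, we obtain
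\[|\Ad H_x|\leq(8\pi+1)^{3L}<27^{3L}<141^{2L}.\]
The square of the dimension of an irreducible representation of a finite group is at most the index of its centre. So every irreducible representation of $H_x$ has dimension less than $141^L$. By the Weyl dimension formula, $\dim V_{140\rho^\vee}=141^L$. Hence $H_x$ acts reducibly on $V_{140\rho^\vee}$.
\end{proof}

\begin{remark}
This is the only source of the condition $g\geq72$. For $G=\mathrm{PGL}_2$, every finite subgroup of $\mathrm{SL}_2(\BC)$ acts reducibly on $\mathrm{Sym}^6\BC^2$. So Theorems \ref{main}(2) and \ref{ST} hold for this group as soon as $g\geq5$.
\end{remark}

\end{document}
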